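\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title{Direct integral decomposition of metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every complete separable metric space is, in a unique way, the product of a Hilbert space and a direct integral of irreducible spaces other than the line. Uniqueness fails without separability. For arbitrary complete spaces $X$ and $Y$, the exponents $m$ for which $X^m$ and $Y^m$ are isometric, if there are any, are the multiples of a single number, and every number occurs.
\end{abstract}

\maketitle

\section{Introduction}

A metric space is \emph{irreducible} if it has more than one point and is not a direct product of two spaces with more than one point. The \emph{direct integral} $\int_\Omega X_\omega\,d\mu$ of a measurable family of pointed metric spaces is the space of its square integrable sections with the $L^2$-metric, see Section \ref{sec: notation}. A \emph{homothety} with factor $\lambda>0$ is a bijection which multiplies all distances by $\lambda$.

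Our main result is a de Rham theorem for all complete separable spaces.

\begin{thm}\label{thm: main}
Every complete separable metric space $X$ has a decomposition
$$X=H\times\int_\Omega X_\omega\,d\mu\,,$$
where $H$ is a Hilbert space and every $X_\omega$ is irreducible and not isometric to $\R$. In any such decomposition, the factors of the integral are exactly the integrals over the Borel subsets of $\Omega$.

The decomposition is unique in the following sense. Every isometry onto another such product $H'\times\int_{\Omega'}X'_{\omega'}\,d\mu'$ is the product of an isometry $H\to H'$ and a map $F$ of the form
$$(Fx)(\phi(\omega))=f_\omega(x(\omega))\,.$$
Here $\phi$ is a Borel isomorphism between conull subsets of $\Omega$ and $\Omega'$, the map $f_\omega:X_\omega\to X'_{\phi(\omega)}$ is a homothety with factor $\lambda(\omega)$, and $\mu=\lambda^2\cdot\phi^*\mu'$.
\end{thm}

In particular, this describes all isometries of $X$. Separability cannot be removed from the uniqueness statement: in Subsection \ref{subsec: nonsep} we find irreducible complete spaces $M$ and $M'$ which are not homothetic, but whose spaces of $L^2$-maps are isometric.

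The factor $H$ was found by Foertsch, Lytchak and Soultanis \cite{FLS}, who proved that a complete space is uniquely the product of a Hilbert space and a space without splitting lines. Decompositions into irreducible factors were known for Riemannian manifolds \cite{dR}, \cite{EH} and for geodesic spaces of finite affine rank \cite{FL}. The closest earlier work is by Lytchak \cite{Ly}. He obtained such a decomposition for all proper spaces. For complete spaces without splitting lines, he proved that any two decompositions have a common refinement, and he separated the atomic part of the resulting Boolean algebra from its atomless part. The atomless part corresponds to a factor which has no irreducible factors at all. Theorem \ref{thm: main} decomposes this factor as well. For certain spaces of $L^2$-maps into manifolds and CAT(0) spaces, the isometries were determined by Lenze \cite{Le1}, \cite{Le2}. Our proof follows the pattern of von Neumann's reduction theory \cite{vN}; see \cite{Be} for a related theory of Banach spaces.

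Ulam asked whether $X^2\cong Y^2$ implies $X\cong Y$, \cite[Problem 77(b)]{Mau}. This fails for non-complete spaces \cite{Fou}. Lytchak \cite{Ly} showed that $n$-th roots are unique for proper spaces and for pointed complete spaces, and that square roots of complete spaces are not unique. For compact spaces and all $\ell^p$-products, see Ishiki \cite{Ish}. The next theorem determines the possible sets of exponents. It does not assume separability.

\begin{thm}\label{thm: powers}
For complete metric spaces $X$ and $Y$, the set
$$\{m\geq1:\ X^m\cong Y^m\}$$
is empty or consists of all multiples of some $n\geq 1$. Every $n$ is realized by a pair of closed convex subsets of a separable Hilbert space.
\end{thm}

Thus complete spaces with isometric cubes need not be isometric, but complete spaces with isometric squares and isometric cubes are. The examples combine Theorem \ref{thm: main} with graphs constructed by Kun \cite{Kun}. The idea of integrating rigid spaces over a graph without a measurable matching is due to Lytchak \cite{Ly}, who used the $2$-regular graph of Laczkovich \cite{Lac} and discrete fibers.

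The first half of Theorem \ref{thm: powers} follows from a cancellation law. In the language of \cite{AGOP}, it says that the direct product of complete spaces is separative.

\begin{thm}\label{thm: cancel}
Let $X,Y,Z$ be complete metric spaces with $X\times Z\cong Y\times Z$. If $Z$ is isometric to a factor of a finite power of $X$ and to a factor of a finite power of $Y$, then $X\cong Y$.
\end{thm}

\section{Notation}\label{sec: notation}

\subsection{Decompositions}
Metric spaces are non-empty, all metrics are called $d$, and $\cong$ stands for the existence of a surjective isometry. In a direct product, the squared distances of the factors are added. A \emph{splitting line} is a fiber $\R\times\{z\}$ of a decomposition $X=\R\times Z$.

A decomposition $X=A\times B$ is the same as a pair $(a,b)$ of pseudometrics on $X$ with $a^2+b^2=d^2$, such that for all $x,y\in X$ there is some $z$ with $a(z,x)=b(z,y)=0$. Given a base point $o$, the \emph{factor projection} of the decomposition is the map $P:X\to X$, $P(x_A,x_B)=(x_A,o_B)$. We write $d_P(x,y)=d(Px,Py)=a(x,y)$, and we denote by $X_P$ the factor $A$, pointed by $o_A$. The projection $P$ and the pseudometric $d_P$ determine each other.

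\subsection{Direct integrals}
For the following notions, compare \cite{Mo}. Let $\Omega$ be a standard Borel space with a $\sigma$-finite measure $\mu$. A \emph{field} over $\Omega$ is a family of complete metric spaces $X_\omega$ with sections $e_0,e_1,\dots$, such that the points $e_i(\omega)$ are dense in $X_\omega$ and the functions
$$d_\omega(i,j):=d(e_i(\omega),e_j(\omega))$$
are Borel in $\omega$. A section $x$ is \emph{Borel} if all functions $d(x(\omega),e_i(\omega))$ are Borel. The direct integral $Y=\int_\Omega X_\omega\,d\mu$ consists of the Borel sections at finite distance from the base point $o=e_0$, modulo null sets, where
$$d^2(x,y)=\int_\Omega d^2(x(\omega),y(\omega))\,d\mu\,.$$

As for ordinary $L^2$-spaces, $Y$ is complete and separable, and a convergent sequence has a subsequence converging almost everywhere. The space $\Omega$ is covered by countably many sets on each of which $e_i$ agrees with an element of $Y$. Hence the values of any dense sequence in $Y$ are dense in almost every $X_\omega$. After discarding a null set, any dense sequence starting with $o$ may therefore serve as $(e_i)$.

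For a Borel set $E\subset\Omega$, let $P_Ex$ be the section equal to $x$ on $E$ and to $o$ elsewhere. Then $P_E$ is a factor projection of $Y$, with factor $\int_EX_\omega\,d\mu$.

\section{Factor projections}

The results of this section are essentially contained in \cite{FLS} and \cite{Ly}. The linearization below, which goes back to Schoenberg \cite{Sch}, was introduced for this purpose in \cite{Ly}. We include proofs, since translations give a short route to the commutation theorem of \cite{Ly}.

\subsection{Linearization}
Let $X$ be a metric space with base point $o$. Extend
$$\langle x,y\rangle:=\tfrac12\big(d^2(x,o)+d^2(y,o)-d^2(x,y)\big)$$
bilinearly to the free real vector space on $X$, and let $V$ be the quotient by the kernel of this form. Since $\langle x-y,x-y\rangle=d^2(x,y)$, we can regard $X$ as a subset of $V$, with $o=0$. The form on $V$ is non-degenerate, but it may be indefinite. For every $w\in V$, the function $\langle\cdot,w\rangle$ is continuous on $X$. Therefore, linear relations between points of $X$ pass to limits.

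\begin{lem}\label{lem: linear}
The factor projections of $X$ are exactly the restrictions of the self-adjoint linear idempotents $P:V\to V$ which satisfy
\begin{equation}\label{eq: mix}
Px+(1-P)y\in X\quad\text{for all }x,y\in X\,.
\end{equation}
\end{lem}

\begin{proof}
If $X=A\times B$, then $\langle x,y\rangle=\langle x_A,y_A\rangle+\langle x_B,y_B\rangle$. Hence $\langle Px,y\rangle=\langle x,Py\rangle$, so $P$ induces a self-adjoint idempotent of $V$. The vector in \eqref{eq: mix} equals $(x_A,y_B)$, because both have the same products with all points of $X$. Conversely, \eqref{eq: mix} shows that $X$ is the sum of its orthogonal subsets $P(X)$ and $(1-P)(X)$.
\end{proof}

\subsection{Translations}
Let $X$ be complete and set
$$T:=\{v\in V:\ X+v=X\}\,,\qquad H:=\{v\in V:\ \R v\subset T\}\,.$$
The group $T$ is contained in $X$, and $\langle v,v\rangle>0$ for $0\neq v\in T$. If $(v_k)$ is a Cauchy sequence in $T$, then so are the sequences $(x\pm v_k)$ in $X$. Hence $T$ is complete. In the same way $H$ is complete, so $H$ is a Hilbert space. Every factor projection $P$ preserves $T$, and thus $H$, because
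$$x\pm Pv=P(x\pm v)+(1-P)x\in X\quad\text{for }x\in X,\ v\in T\,.$$

\begin{prop}\label{prop: commute}
The space $H$ is the image of a factor projection $P_H$ which commutes with all factor projections. The splitting lines through $o$ are the one-dimensional subspaces of $H$. If $H=0$, then any two factor projections commute.
\end{prop}

\begin{proof}
The triangle inequality gives $|\langle x,y\rangle|\leq d(x,o)\,d(y,o)$ for $x,y\in X$. So every $w\in V$ defines a bounded functional on $H$, and every closed subspace $L\subset H$ admits an orthogonal projection $P_L:V\to L$. It satisfies \eqref{eq: mix}, since $y+P_L(x-y)\in X$. Conversely, if $X=\R\times Z$, $o=(0,z_0)$ and $v=(1,z_0)$, then $(s,z)+tv=(s+t,z)$ in $V$, so $v\in H$. A factor projection is self-adjoint and preserves $H$, hence it commutes with $P_H$.

Now let $H=0$, let $P,Q$ be factor projections, and set $S=QP(1-Q)$. For $x,y\in X$, the point $u=Qx+(1-Q)y$ lies in $X$. So do
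$$z_+=Pu+(1-P)Qx\quad\text{and}\quad z_-=PQx+(1-P)u\,.$$
Since $Qz_\pm+(1-Q)x=x\pm Sy$, we obtain $Sy\in T$.

The completion of the rational span of $T$ is a Hilbert space. It contains $T$ as a closed subgroup, and $P,Q$ act on it as orthogonal projections. Set $A=QPQ$ and $C=A(1-A)=SS^*$. The polynomials $g_k(s)=\frac12(1-(1-2s)^k)$ have integer coefficients, and $s(1-s)g_k(s)$ converges to $\frac12s(1-s)$ uniformly on $[0,1]$. As $0\leq A\leq1$, we get
$$\tfrac12Cv=\lim_{k\to\infty}Cg_k(A)v\quad\text{for }v\in T\,.$$
Thus the closure of the group $C(T)$ in $T$ is invariant under division by $2$. Being complete, it is invariant under multiplication by all real numbers. So it lies in $H$, and $C(T)=0$.

For $v=Sy$ we have $S^*v\in T$ and $\langle S^*v,S^*v\rangle=\langle Cv,v\rangle=0$. Hence $S^*v=0$ and $\langle v,v\rangle=\langle y,S^*v\rangle=0$. Therefore $S=0$. This means $QP=QPQ$, and taking adjoints gives $PQ=QP$.
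\end{proof}

We write $X=H(X)\times X^0$ for the decomposition given by $P_H$. It is the unique decomposition into a Hilbert space and a space without splitting lines, and every isometry respects it, \cite[Theorem 1.1]{FLS}. Since factor projections commute with $P_H$, we have
\begin{equation}\label{eq: hilb}
H(X\times Y)=H(X)\times H(Y)\,,\qquad(X\times Y)^0=X^0\times Y^0\,.
\end{equation}

\subsection{The Boolean algebra}
\begin{lem}\label{lem: boolean}
Let $X$ be complete and without splitting lines. The factor projections form a complete Boolean algebra $\B(X)$, in which $P\leq Q$ if and only if $d_P\leq d_Q$. For all $x,y\in X$, the function $m_{x,y}(P)=d_P^2(x,y)$ is a countably additive measure on $\B(X)$.
\end{lem}

\begin{proof}
We have $PQx+(1-PQ)y=P(Qx+(1-Q)y)+(1-P)y$. Hence the commuting idempotents in question are closed under products and complements, and form a Boolean algebra. If $P=PQ$, then $d_P\leq d_Q$. If $d_P\leq d_Q$, then $d_P(x,Qx)=0$, so $P=PQ$. The function $m_{x,y}(P)=\langle P(x-y),x-y\rangle$ is finitely additive.

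Let $(P_\alpha)$ be an increasing net. Then $a=\sup d_{P_\alpha}$ and $b=\inf d_{1-P_\alpha}$ are pseudometrics with $a^2+b^2=d^2$. The points $z_\alpha=P_\alpha x+(1-P_\alpha)y$ satisfy
$$d^2(z_\alpha,z_\beta)=m_{x,y}(P_\beta)-m_{x,y}(P_\alpha)\quad\text{for }\alpha\leq\beta\,.$$
So they converge to a point $z$, and $a(z,x)=b(z,y)=0$. Thus $(a,b)$ is a decomposition. Its factor projection is $\sup P_\alpha$, and $m_{x,y}(\sup P_\alpha)=\sup m_{x,y}(P_\alpha)$.
\end{proof}

We record three consequences for such spaces. First, the algebra does not depend on the base point: an isometry $F:X\to X'$ induces an isomorphism $F_*:\B(X)\to\B(X')$ and isometries $X_P\to X'_{F_*P}$. Second, $\B(X\times X')=\B(X)\times\B(X')$. Third, if $P$ is the supremum of disjoint elements $P_1,P_2,\dots$, then $X_P$ is the pointed $\ell^2$-product of the spaces $X_{P_k}$. Indeed, $X_P$ is complete, embeds isometrically into this product, and contains all finitely supported sequences.

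\section{Main observation}

Irreducibility of the fibers can be read off from the factors of the integral.

\begin{prop}\label{prop: reduced}
For a direct integral $Y=\int_\Omega X_\omega\,d\mu$, the following are equivalent.
\begin{enumerate}
\item Almost every $X_\omega$ is irreducible and not isometric to $\R$.
\item The space $Y$ has no splitting lines, and $E\mapsto P_E$ is an isomorphism from the measure algebra of $\Omega$ onto $\B(Y)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $(e_i)$ is a dense sequence in $Y$. Call a pair $(a,b)$ of pseudometrics on $\N$ \emph{admissible at $\omega$} if
$$a^2+b^2=d_\omega^2\quad\text{and}\quad\inf_k\big(a(k,i)+b(k,j)\big)=0\ \text{ for all }i,j\,.$$
Let $A$ and $B$ be the complete metric spaces defined by $a$ and $b$. Admissibility says that $e_i(\omega)\mapsto(i,i)$ extends to an isometric embedding $X_\omega\to A\times B$ with dense image. Since $X_\omega$ is complete, admissible pairs correspond exactly to decompositions of $X_\omega$.

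Assume (1). Let $Q$ be a factor projection of $Y$ which commutes with all $P_E$. We claim that $Q=P_G$ for some Borel set $G$. Enlarge the sequence $(e_i)$ so that it is closed under $(x,y)\mapsto Qx+(1-Q)y$. Set
$$a_\omega(i,j)=d\big((Qe_i)(\omega),(Qe_j)(\omega)\big)\,,$$
and define $b_\omega$ in the same way from $1-Q$. For every Borel set $E$,
$$\int_Ea_\omega^2(i,j)\,d\mu=\langle P_EQ(e_i-e_j),e_i-e_j\rangle\,,$$
and similarly for $b_\omega$. Hence $a_\omega^2+b_\omega^2=d_\omega^2$ almost everywhere. If $e_k=Qe_i+(1-Q)e_j$, then $a_\omega(k,i)=b_\omega(k,j)=0$ almost everywhere. So $(a_\omega,b_\omega)$ is admissible at almost every $\omega$. By irreducibility, $a_\omega=d_\omega$ almost everywhere on $G=\{\omega:a_\omega\neq0\}$. Integrating, we get $d_Q=d_{P_G}$, which proves the claim.

By Proposition \ref{prop: commute}, the claim applies to $P_H$. Thus $H(Y)=\int_GX_\omega\,d\mu$ for some $G$. Let $L$ be a countable dense rational subspace of $H(Y)$. For $v,w\in L$, let $\beta_\omega(v,w)$ be the product $\langle v(\omega),w(\omega)\rangle$, formed in $X_\omega$ with base point $e_0(\omega)$. Then
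$$\int_E\beta_\omega(v,w)\,d\mu=\langle P_Ev,w\rangle$$
for all $E$. Hence, for almost every $\omega\in G$, the function $\beta_\omega$ is $\Q$-bilinear on $L$, and $d^2(v(\omega),w(\omega))=\beta_\omega(v-w,v-w)$. As the values of $L$ are dense in $X_\omega$, this fiber is a Hilbert space. The only irreducible Hilbert space is $\R$, so $G$ is a null set.

Thus $Y$ has no splitting lines. Now all factor projections commute, and the claim shows that $E\mapsto P_E$ is surjective. It is injective on the measure algebra because the fibers have more than one point. This proves (2).

Assume (2). The set $E$ of all $\omega$ for which $X_\omega$ is a point is Borel and has $P_E=0$. So it is a null set.

For the other two conditions we use the Jankov--von Neumann theorem, \cite[Theorems 18.1 and 21.10]{Ke}. Let $W$ be a Borel subset of the product of $\Omega$ and a Polish space. Then either the projection of $W$ to $\Omega$ is a null set, or $W$ contains the graph of a Borel map defined on a Borel set $E$ of positive measure.

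Let first $W$ be the Borel set of all $(\omega,a,b)$ such that $(a,b)$ is admissible at $\omega$ and $a\neq0\neq b$. Suppose that there is a Borel selection $(a_\omega,b_\omega)$ on a set $E$ of positive measure. Extend it by $(d_\omega,0)$ outside $E$. We obtain fields $A_\omega$ and $B_\omega$ with $X_\omega=A_\omega\times B_\omega$, and so
$$Y=\int_\Omega A_\omega\,d\mu\times\int_\Omega B_\omega\,d\mu\,.$$
By (2), the factor projection of this decomposition is some $P_G$. Evaluating its pseudometric on $P_{E'}e_i$ and $P_{E'}e_j$ gives
$$\int_{E'}a_\omega^2(i,j)\,d\mu=\int_{E'\cap G}d_\omega^2(i,j)\,d\mu$$
for all Borel sets $E'$. Hence $b_\omega=0$ almost everywhere on $G$ and $a_\omega=0$ almost everywhere outside $G$. This contradicts the choice made on $E$. So almost every fiber is irreducible.

Finally, let $W$ be the Borel set of all $(\omega,(t_i))$ such that $(t_i)$ is a dense sequence in $\R$ with $t_0=0$ and $|t_i-t_j|=d_\omega(i,j)$. A Borel selection on a set $E$ of positive measure would identify the factor $\int_EX_\omega\,d\mu$ with $L^2(E,\mu)$. Then $Y$ would have a splitting line. So almost no fiber is isometric to $\R$.
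\end{proof}

\section{Existence and uniqueness}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Write $X=H\times Y$ with $Y=X^0$. If $Y$ is a point, take $\Omega=\emptyset$. Otherwise, let $y_0=o,y_1,\dots$ be dense in $Y$, and choose $c_i>0$ such that $\mu=\sum_ic_i\,m_{y_i,o}$ is a probability measure on $\B(Y)$. The symmetric difference of $P,Q\in\B(Y)$ is $(P-Q)^2$, hence
$$\mu(P\triangle Q)=\sum_ic_i\,d^2(Py_i,Qy_i)\,.$$
So $\mu$ is strictly positive, and $\B(Y)$ is separable in the metric $\mu(P\triangle Q)$. By Carath\'eodory's theorem, $(\B(Y),\mu)$ is the measure algebra of a standard probability space $(\Omega,\mu)$. Denote by $Q_E\in\B(Y)$ the element corresponding to a Borel set $E$.

The Radon--Nikodym theorem gives Borel functions $d_\omega(i,j)\geq0$ with
$$d^2_{Q_E}(y_i,y_j)=\int_Ed^2_\omega(i,j)\,d\mu\,.$$
They satisfy the triangle inequality almost everywhere. Otherwise, there would be numbers $s,t$ and a set $E$ of positive measure on which $d_\omega(i,j)\leq s$, $d_\omega(j,k)\leq t$ and $d_\omega(i,k)>s+t$. This would violate the triangle inequality for $d_{Q_E}$. After discarding a null set, every $d_\omega$ is thus a pseudometric on $\N$. Let $X_\omega$ be the complete metric space which it defines, and let $e_i(\omega)$ be the point given by $i$.

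The assignment $y_i\mapsto e_i$ extends to an isometric embedding
$$J:Y\to\int_\Omega X_\omega\,d\mu\,,$$
and $d_{Q_E}(x,y)=d_{P_E}(Jx,Jy)$ by continuity. Therefore $J(Q_Ex+(1-Q_E)y)$ agrees with $Jx$ on $E$ and with $Jy$ outside $E$. So the image of $J$ contains all sections patched together from finitely many $e_i$. These sections are dense: given a section $x$ in the integral, choose at each $\omega$ the first point among $e_0(\omega),\dots,e_k(\omega)$ which is closest to $x(\omega)$, and apply dominated convergence. As $Y$ is complete, $J$ is onto.

The map $J$ identifies $Q_E$ with $P_E$. Hence condition (2) of Proposition \ref{prop: reduced} holds, and (1) follows. Discarding another null set, we obtain the required decomposition.

Consider now any two decompositions as in the theorem. By Proposition \ref{prop: reduced}, their integrals $Y$ and $Y'$ have no splitting lines, and their factors are as stated. Thus an isometry $H\times Y\to H'\times Y'$ is the product of an isometry $H\to H'$ and an isometry $F:Y\to Y'$. The map $F_*$ is an isomorphism of the Boolean algebras of Borel sets modulo null sets. It is therefore induced by a Borel isomorphism $\phi$ between conull sets, \cite[Theorem 15.10]{Ke}. Identify $\Omega$ with $\Omega'$ by $\phi$, and write $\mu=\lambda^2\mu'$ with $0<\lambda<\infty$. For all $x,y\in Y$ and all $E$,
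$$\int_Ed^2(x(\omega),y(\omega))\,d\mu=\int_Ed^2\big((Fx)(\omega),(Fy)(\omega)\big)\,d\mu'\,.$$
Let $(y_i)$ be dense in $Y$. For almost every $\omega$, the assignment $y_i(\omega)\mapsto(Fy_i)(\omega)$ multiplies distances by $\lambda(\omega)$, and it has dense domain and dense image. So it extends to a homothety $f_\omega:X_\omega\to X'_\omega$. The identity $(Fx)(\omega)=f_\omega(x(\omega))$ passes from the $y_i$ to all $x\in Y$ along almost everywhere convergent subsequences.
\end{proof}

\section{Cancellation}

In this section the spaces need not be separable. We model an isometry $X\times Z\times Z\to Y\times Z\times Z$ by a Borel bijection. We then remove one copy of $Z$ in such a way that the return times of this bijection stay bounded.

\subsection{A selection lemma}
We use two results from descriptive combinatorics.

By \cite[Lemma 7.3]{KM}, every Borel family of finite sets, each contained in a class of a countable Borel equivalence relation, has a maximal disjoint subfamily which is Borel.

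By \cite[Theorem 1.5]{CMT}, if all components of a Borel graph are $3$-regular trees, then for any Borel probability measure there is a Borel map $f$, defined on a conull set, which sends every vertex to a neighbor and has no infinite backward orbits. In particular, $f(f(w))=w$ never holds.

\begin{lem}\label{lem: select}
Let $\Omega=A\sqcup B\sqcup D$ be a Borel partition of a standard Borel space, and let $\nu$ be a finite Borel measure on $\Omega$. Let $\phi:A\cup D\to B\cup D$ be a Borel bijection, and let $\iota$ be a Borel involution of $D$ without fixed points. Then there are a $\nu$-null Borel set $N$, invariant under $\phi^{\pm1}$ and $\iota$, and a Borel set $R\subset D\setminus N$ with the following properties.
\begin{enumerate}
\item $R$ contains exactly one point of each pair $\{p,\iota p\}\subset D\setminus N$.
\item If $p,\phi p,\dots,\phi^6p$ lie in $D\setminus N$ and $\phi^2p\neq p$, then one of these points lies in $R$.
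\end{enumerate}
\end{lem}

\begin{proof}
Enumerate the finite compositions $g_k$ of the partial maps $\phi^{\pm1}$ and $\iota$, including the identity. Set $\nu'(E)=\sum_k2^{-k}\nu(g_kE)$. Every $\nu'$-null Borel set lies in an invariant $\nu$-null Borel set.

Choose a maximal disjoint Borel family of three-element sets of the form $\{q,\phi q,\phi^2q\}\subset D$, and call its members \emph{windows}. In the situation of (2), the set $\{\phi^2p,\phi^3p,\phi^4p\}$ meets a window by maximality. This window is contained in $\{p,\dots,\phi^6p\}$. So it suffices to select in a Borel way one point from each window outside $N$, such that no two selected points are exchanged by $\iota$. The selection can then be enlarged to a Borel set satisfying (1).

Consider the multigraph whose vertices are the windows and whose edges are the pairs $\{q,\iota q\}$ meeting a window. If only one point of the pair lies in a window, we regard the pair as a loop at this window. We have to assign to each vertex an incident edge, with distinct edges for distinct vertices.

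Choose a maximal Borel family of vertex-disjoint cycles, counting loops and double edges as cycles, and orient them in a Borel way. To a vertex on a chosen cycle assign its outgoing edge. To every other vertex in a component containing a cycle, assign an edge leading closer to the chosen cycles. These edges are distinct.

The remaining components are $3$-regular trees. Push $\nu'$ forward to their vertices. The result of \cite{CMT} gives a map $f$ outside a null set of windows, and we assign to $w$ the edge from $w$ to $f(w)$. Let $N$ be an invariant $\nu$-null Borel set containing the exceptional windows.
\end{proof}

\subsection{Removing one copy}
\begin{prop}\label{prop: two}
Let $X,Y,Z$ be complete and without splitting lines. If $X\times Z\times Z\cong Y\times Z\times Z$, then $X\times Z\cong Y\times Z$.
\end{prop}

\begin{proof}
Fix base points and an isometry $F:X\times Z\times Z\to Y\times Z\times Z$. There are countable subalgebras $\mathcal A_X,\mathcal A_Y,\mathcal A_Z$ of $\B(X),\B(Y),\B(Z)$ with
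$$F_*(\mathcal A_X\times\mathcal A_Z\times\mathcal A_Z)=\mathcal A_Y\times\mathcal A_Z\times\mathcal A_Z\,.$$
To find them, start with the trivial subalgebras and adjoin, countably many times, the components of all images and preimages under $F_*$.

Let $A$ and $B$ be the Stone spaces of $\mathcal A_X$ and $\mathcal A_Y$. Let $D=D_1\sqcup D_2$ consist of two copies of the Stone space of $\mathcal A_Z$, exchanged by $\iota$. These spaces are compact and metrizable, and $F_*$ is induced by a homeomorphism $\phi:A\cup D\to B\cup D$.

Set $\Omega=A\sqcup B\sqcup D$ and $U=X\times Y\times Z\times Z$. The clopen subsets of $\Omega$ form a subalgebra of $\B(U)$. By the Loomis--Sikorski theorem, this inclusion extends uniquely to a $\sigma$-homomorphism $\Theta$ from the Borel sets of $\Omega$ to $\B(U)$. By uniqueness, $\Theta$ intertwines $\phi$ with $F_*$, and $\iota$ with the exchange of the two copies of $Z$. The pointed spaces $U_E:=U_{\Theta(E)}$ therefore have the following properties.
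\begin{enumerate}
\item[(a)] For a countable Borel partition $E=\bigsqcup E_k$, the space $U_E$ is the pointed $\ell^2$-product of the $U_{E_k}$.
\item[(b)] $U_E\cong U_{\iota E}$ for $E\subset D$.
\item[(c)] For $E\subset A\cup D$, the map $F$ induces an isometry $U_E\to U_{\phi E}$.
\end{enumerate}
Let $\nu(E)$ be the squared distance between the base point of $U_{\phi E}$ and the image of the base point of $U_E$ in (c). By Lemma \ref{lem: boolean}, $\nu$ is a finite Borel measure on $A\cup D$. Extend it by zero to $B$, and take $N$ and $R$ from Lemma \ref{lem: select}. Then $Z\cong Z'\times Z''$, where $Z'=U_{D_1\setminus N}$ and $Z''=U_{D_1\cap N}$.

We first work outside $N$. By property (2) of the lemma, the forward trajectory of each point of $(A\setminus N)\cup R$ reaches $(B\setminus N)\cup R$ after at least one and at most seven steps. For points of period one or two this is trivial. The same holds backwards. Hence the first return map is a Borel bijection between these two sets, and it agrees on each of at most seven pieces with a power of $\phi$. A finite product of isometries is an isometry, regardless of base points. Moreover, $U_R\cong Z'$ by (b) and property (1). Thus (a) and (c) give
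\begin{equation}\label{eq: outside}
U_{A\setminus N}\times Z'\cong U_{B\setminus N}\times Z'\,.
\end{equation}

Inside $N$, the isometries in (c) preserve base points. So (a) and (c) give $U_E\cong U_{E'}$ whenever there is a Borel bijection $E\to E'$ between subsets of $N$ which agrees on each of countably many pieces with a power of $\phi$.

Let $A_0\subset A\cap N$ be the set of points whose trajectories end in $B$, and let $B_0$ be the set of their endpoints. Then $U_{A_0}\cong U_{B_0}$. Partition the rest of $A\cap N$ into Borel sets $A_1$ and $A_2$, such that the trajectories starting in $A_i$ visit $D_i$ infinitely often. On these trajectories, send each point of $A_i\cup D_i$ to the next point in $D_i$, and fix all other points of $D_i\cap N$. This is a bijection from $A_i\cup(D_i\cap N)$ onto $D_i\cap N$. Hence $U_{A_i}\times Z''\cong Z''$ for $i=1,2$, and so $U_{A\cap N}\times Z''\cong U_{A_0}\times Z''$. The same argument applies to $\phi^{-1}$ and $B$. Therefore
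$$U_{A\cap N}\times Z''\cong U_{A_0}\times Z''\cong U_{B_0}\times Z''\cong U_{B\cap N}\times Z''\,.$$
Together with \eqref{eq: outside}, this gives $X\times Z\cong Y\times Z$.
\end{proof}

The remaining step is the standard reduction from \cite[Lemma 2.1]{AGOP}.

\begin{proof}[Proof of Theorem \ref{thm: cancel}]
By \eqref{eq: hilb}, the hypotheses pass to the Hilbert factors and to their complements. The dimensions of the Hilbert factors are cardinals with $x+z=y+z$ and $z\leq kx$, $z\leq ky$ for some finite $k$. This implies $x=y$, whether $z$ is finite or infinite. So we may assume that there are no splitting lines.

A factor of a product is then a product of factors. Applying this twice, we write $Z\cong Z_1\times\dots\times Z_r$, where each $Z_i$ is isometric to a factor of $X$ and to a factor of $Y$. Let $X\cong X'\times Z_r$, $Y\cong Y'\times Z_r$ and $W=Z_1\times\dots\times Z_{r-1}$. Proposition \ref{prop: two}, applied to $X'\times W$, $Y'\times W$ and $Z_r$, gives $X\times W\cong Y\times W$. Induction on $r$ finishes the proof.
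\end{proof}

\section{Examples and end of proof}

In a tree metric or an ultrametric $\rho$, any four points satisfy the \emph{four-point condition}: the largest of the three sums
$$\rho(p,q)+\rho(r,s)\,,\quad\rho(p,r)+\rho(q,s)\,,\quad\rho(p,s)+\rho(q,r)$$
is attained at least twice. For the corners of a non-degenerate Euclidean rectangle, this fails both for the distances and for their squares.

\subsection{Convex fibers}
Fix $n\geq2$. By \cite[Theorem 1]{Kun}, there is a measure preserving Borel graph on a standard probability space $(\Omega,\mu)$ with the following properties. Its components are $n$-regular trees. There is a Borel partition $\Omega=A\sqcup B$ such that each edge $e$ joins a vertex $a(e)\in A$ to a vertex $b(e)\in B$. Finally, every integrable circulation vanishes.

To spell out the last property, let $\eta$ be the measure on the edge set $\mathcal E$ obtained by integrating the counting measures on the fibers of $a$, or equivalently of $b$, against $\mu$. If $g\in L^1(\mathcal E,\eta)$ has sum zero over the edges at almost every vertex, then $g=0$ almost everywhere.

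Choose an injective Borel function $\ell:\Omega\to[1,2]$. Let $\Gamma$ be the component of $\omega\in\Omega$. Give its edges length $1$, and attach to each vertex $v$ a new leaf by an edge of length $\ell(v)$. Call the resulting tree $\Gamma^+$, its path metric $\rho$, and the length of an edge $|e|$. In the $\ell^2$-space over the edges of $\Gamma^+$, assign to each vertex $v$ the vector
$$\xi_\omega(v)=\sum_{e\subset[\omega,v]}\sqrt{|e|}\;\mathbf 1_e\,.$$
Then $\|\xi_\omega(v)-\xi_\omega(w)\|^2=\rho(v,w)$. Let $K_\omega$ be the closed convex hull of these vectors, with base point $0=\xi_\omega(\omega)$.

\begin{lem}\label{lem: fibers}
The space $K_\omega$ is irreducible and not isometric to $\R$. A homothety $K_\omega\to K_{\omega'}$ exists if and only if $\omega$ and $\omega'$ lie in the same component. In this case it is unique, it is an isometry, and it sends $0$ to a point of squared norm $\rho(\omega,\omega')$.
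\end{lem}

\begin{proof}
We claim that the extreme points of $K_\omega$ are the vectors $\xi_\omega(v)$. The normalized coordinates $t_e(x)=x_e/\sqrt{|e|}$ take values in $[0,1]$ on $K_\omega$, and values in $\{0,1\}$ at the $\xi_\omega(v)$. So these vectors are extreme.

Let $x\in K_\omega$ satisfy $0<t_e(x)<1$ for some $e$. Approximate $x$ by finite convex combinations of the $\xi_\omega(v)$. Write them as $s_ky_k+(1-s_k)z_k$ with $y_k,z_k\in K_\omega$, $t_e(y_k)=1$ and $t_e(z_k)=0$. Then $s_k\to t_e(x)$. All coordinates are non-negative, so $y_k$ and $z_k$ are bounded. Passing to weak limits, we see that $x$ is not extreme.

Hence an extreme point has all normalized coordinates in $\{0,1\}$, and thus finite support. Throughout $K_\omega$, the sum of the $t_e$ over the edges leaving a vertex away from $\omega$ is at most the normalized coordinate of the incoming edge, and at most $1$ at $\omega$ itself. So the support is a path starting at $\omega$. This proves the claim. In particular, $K_\omega$ is not isometric to $\R$.

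By Lemma \ref{lem: linear}, a decomposition of $K_\omega$ is an orthogonal sum of two convex sets. The extreme points of $K_\omega$ are the sums of extreme points of the summands. Since $K_\omega$ is the closed convex hull of its extreme points, a summand which is not a point has at least two extreme points. A non-trivial decomposition would thus produce four vectors $\xi_\omega(v)$ forming a rectangle. This contradicts the four-point condition for $\rho$.

A homothety between convex subsets of Hilbert spaces is affine. So a homothety $K_\omega\to K_{\omega'}$ is determined by a bijection between the vertex sets of the two trees which rescales $\rho$. This bijection preserves betweenness, hence it is an isomorphism of trees. Edges not ending in a leaf have length $1$, so the factor is $1$. The lengths of the other edges are then preserved too. Since $\ell$ is injective, the two components coincide and the bijection is the identity. Conversely, if the components coincide, then $\xi_\omega(v)\mapsto\xi_{\omega'}(v)$ preserves distances and extends to an isometry of the closed convex hulls.
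\end{proof}

\subsection{Powers}
\begin{proof}[Proof of Theorem \ref{thm: powers}]
The set of exponents in question is closed under addition. Suppose that it contains $k<m$, and put $Z=X^k\cong Y^k$. Then $X^{m-k}\times Z\cong Y^{m-k}\times Z$. By Theorem \ref{thm: cancel}, the set contains $m-k$. So, if it is not empty, it consists of the multiples of its least element.

The value $n=1$ is realized by $X=Y$. Let $n\geq2$ and use the notation above. By the Lusin--Novikov theorem, we can enumerate the edges of $\Gamma^+$ in a way that depends on $\omega$ in a Borel manner. The $K_\omega$ then become subsets of $\ell^2$, and the rational convex combinations of the $\xi_\omega(v)$ make them a field. The spaces
$$X=\int_AK_\omega\,d\mu\,,\qquad Y=\int_BK_\omega\,d\mu$$
are closed convex subsets of the separable Hilbert space $L^2(\Omega,\ell^2)$.

The set $\mathcal E$ splits into $n$ Borel sets, each mapped by $a$ isomorphically onto $(A,\mu)$. The same holds for $b$ and $B$. Hence
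$$X^n\cong\int_{\mathcal E}K_{a(e)}\,d\eta\,,\qquad Y^n\cong\int_{\mathcal E}K_{b(e)}\,d\eta\,.$$
The isometries $K_{a(e)}\to K_{b(e)}$ of Lemma \ref{lem: fibers} move the base point by $1$, and $\eta$ is finite. So they define an isometry $X^n\to Y^n$.

Conversely, let $F:X^m\to Y^m$ be an isometry. These powers are the integrals of the $K_\omega$ over $A'=A\times\{1,\dots,m\}$ and $B'=B\times\{1,\dots,m\}$. By Theorem \ref{thm: main} and Lemma \ref{lem: fibers}, $F$ is induced by a measure preserving isomorphism $\phi:A'\to B'$ which keeps almost every point in its component. Suppressing the second coordinates in $\rho$, we have
$$\int_{A'}\rho(p,\phi(p))\,d\mu=\|F(0)\|^2<\infty\,.$$
Discard a null union of components, so that $\phi$ is a bijection over each remaining component.

For every $p\in A'$, send one unit of flow along the path from $p$ to $\phi(p)$. Since the graph is measure preserving, the number of paths through an edge has $\eta$-integral equal to the last integral. Thus the net flow $g(e)$ from $a(e)$ to $b(e)$ is defined almost everywhere, integer-valued and integrable. Its sum over the edges at almost every vertex is $m$. So $g-m/n$ is an integrable circulation, and it vanishes. Hence $n$ divides $m$.
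\end{proof}

\subsection{Non-separable spaces}\label{subsec: nonsep}
Let $C=\{0,1\}^\N$ carry the uniform product measure and the ultrametric $\rho(x,y)=2^{-k}$, where $k\geq0$ is the first index with $x_k\neq y_k$. Let $M$ be obtained by adding a point $\hat x$ for every $x\in C$, with
$$d(\hat x,y)=1+\rho(x,y)\,,\qquad d(\hat x,\hat y)=2+\rho(x,y)\ \text{ for }x\neq y\,.$$
Set $M'=M\setminus\{\hat0\}$, where $0$ is the zero sequence. Both spaces are complete. They satisfy the four-point condition, so they are irreducible. Both have diameter $3$. In $M$, every non-isolated point has distance exactly $1$ from some isolated point, while in $M'$ this fails for $0$. So $M$ and $M'$ are not homothetic.

Let $L^2(C,M)$ denote, as usual, the space of Borel maps with separable range, modulo null sets.

\begin{prop}
The spaces $L^2(C,M)$ and $L^2(C,M')$ are isometric.
\end{prop}

\begin{proof}
For $\omega\in C$, define an isometry $g_\omega$ of $C$ as follows. Set $g_\omega(\omega)=0$. If $x$ first differs from $\omega$ at the index $k$, set
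$$g_\omega(x)=(\underbrace{0,\dots,0}_{k},1,x_{k+1},x_{k+2},\dots)\,.$$
It extends to an isometry from $M\setminus\{\hat\omega\}$ onto $M'$. For fixed $x$, the point $g_\omega(x)$ takes only countably many values as $\omega$ varies. For fixed $y\neq0$, the point $g_\omega^{-1}(y)$ takes only finitely many values.

A map $u:C\to M$ with separable range takes only countably many values of the form $\hat x$. In particular, $u(\omega)\neq\hat\omega$ almost everywhere. By the preceding paragraph, $\omega\mapsto g_\omega(u(\omega))$ is again a Borel map with separable range, now in $M'$. The same holds for the inverse construction with $g_\omega^{-1}$. These constructions are mutually inverse isometries.
\end{proof}

Thus, without separability, a direct integral does not determine its irreducible fibers, even when the field is constant.

\end{document}
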